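\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bA}{\mathbf A}
\newcommand{\bx}{\mathbf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\sG}{\mathsf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\pd}{\varphi_{\rm dyn}}
\newcommand{\err}{\mathsf{Err}}

\begin{document}

\title[Dynamics for infinite-dimensional liquids]
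{Dynamics for infinite-dimensional liquids:\\ mean-field equations and the glass transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\bf AMS (2020) Subject Classification:} Primary: 82C44. Secondary: 82C31, 82D30, 60K35, 60H10.}

\begin{abstract}
We prove the dynamical mean-field equations that Maimbourg, Kurchan and Zamponi predicted for Brownian particles in infinite dimension. The result holds at every density, for the Mari--Kurchan liquid and for the random Lorentz gas, with a smooth finite-range potential and a Gibbs distributed start. We also determine the large time behavior of these equations. Below an explicit density the motion is diffusive. At and above it each particle stays in a cage, whose size is given by the smallest root of the replica equation.
\end{abstract}

\maketitle

\section{Introduction}

The mean-field theory of glasses predicts that time correlations obey closed equations with memory, whose solution stops relaxing at a sharp density or temperature. For spin glasses much of this has been proved. The present paper concerns the corresponding theory of liquids, which is expected to become exact as the dimension $d$ of space diverges (see the monograph \cite{PUZ}). We study $N$ Brownian particles, started in equilibrium, over time intervals that grow with neither $N$ nor $d$.

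Fix a scaled density $\varphi>0$ and a potential $v\in C^\infty(\R)$, into which the inverse temperature is absorbed. We assume throughout that, for some finite $\ell$,
\begin{equation}\label{eq:v}
f:=-v'\not\equiv0 \ \hbox{ is supported in } [-\ell,\ell], \qquad v=0 \ \hbox{ on } [\ell,\infty).
\end{equation}
No sign condition is imposed. The Boltzmann factor $g:=e^{-v}$ is then bounded away from zero and infinity, and $g'=fg$. Let $\Omega_d$ be the volume of the unit ball of $\R^d$. For $d>2\ell$ we work on the torus $\T=(\R/L\mathbb Z)^d$, where
\begin{equation}\label{eq:density}
N\Omega_d/L^d=\varphi d,\qquad L\ge 8 .
\end{equation}
Writing $|r|$ for the distance from $r\in\T$ to the origin, we call $\sy(r):=d(|r|-1)$ the \emph{gap} of $r$. The disorder $\bA=(A_{ij})$ consists of independent uniform points of $\T$, and
\begin{equation}\label{eq:H}
H_\bA(\bx):=\sum_{(i,j)}v(\sy(r_{ij})),\qquad
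\mu_\bA(d\bx):=Z_\bA^{-1}e^{-H_\bA(\bx)}\,d\bx .
\end{equation}
We treat two models, indexed by the number $\vartheta$ of moving particles in an interacting pair.
\begin{itemize}
\item \emph{The Mari--Kurchan liquid} \cite{MK}, $\vartheta=2$. Here $\bx\in\T^N$, the sum is over $1\le i<j\le N$, and $r_{ij}=-r_{ji}:=x_i-x_j-A_{ij}$.
\item \emph{The random Lorentz gas}, $\vartheta=1$. Here $\bx=x_1\in\T$, the sum is over the pairs $(1,j)$ with $2\le j\le N$, and $r_{1j}:=x_1-A_{1j}$. The $A_{1j}$ are fixed obstacles.
\end{itemize}
Let $W_i$ be independent $d$-dimensional Brownian motions whose coordinates have variance $2t$. The Langevin dynamics
\[
dx_i=-d^{-2}\nabla_iH_\bA(\bx)\,dt+d^{-1}dW_i
\]
is reversible for $\mu_\bA$. Lifting the paths to $\R^d$, the scaled displacements $u_i(t):=d\,(x_i(t)-x_i(0))$ satisfy
\begin{equation}\label{eq:sde}
u_i(t)=W_i(t)+\int_0^tF_i(s)\,ds,\qquad
F_i:=\sum_{j\ne i}f(y_{ij})\,n_{ij},\qquad y_{ij}:=\sy(r_{ij}),\quad n_{ij}:=\frac{r_{ij}}{|r_{ij}|}.
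\end{equation}
In the Lorentz gas we set $u_j=W_j=0$ for $j\ge2$. Under \eqref{eq:density} a particle touches order $d$ others, as many as it has degrees of freedom, so the interaction is not perturbative.

The proposal that glasses become solvable as $d\to\infty$ goes back to \cite{KW}, and the statics was worked out by the replica method in \cite{PZ}. Maimbourg, Kurchan and Zamponi \cite{MKZ} obtained the dynamical equations from a path integral, hereafter the \textsc{mkz} equations, and predicted that their solution arrests at the density where a replica solution first appears. Other heuristic derivations are given in \cite{Sz,AMZ,LBRS}, and a numerical solution in \cite{MSZ}. The version for the Lorentz gas is developed and compared with simulations in \cite{RLG1,RLG2}.

Rigorous dynamical mean-field limits are available for dense Gaussian or orthogonally invariant disorder; see \cite{BDG,CCM,FMWW} and their references. Closed marginal equations are also known for diffusions on sparse trees, with degree and dimension fixed \cite{LRW}. The large time analyses of \cite{GS,DGM} deal with memory kernels that are explicit functions of the correlation. These works do not cover \eqref{eq:sde}. To our knowledge the \textsc{mkz} equations had not been derived rigorously at any positive density, nor had the predicted behavior of their solution been proved. We do both, for the two models above.

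Our starting point is the idea of Dembo and Subag \cite{DS25}, who treat spherical spin glasses and build on \cite{DS24}. They trade a Gibbs distributed initial state for a fixed one, at the price of conditioning the disorder at that state. The conditioned dynamics has a closed limit, whose stationary solution obeys the fluctuation-dissipation relation and may remain confined to a spherical band. We carry this program from Gaussian fields to pair interactions. The conditioning now acts on each pair separately, and a cage takes the place of the band.

\subsection{Gibbs initial state and the limiting dynamics}
Call $\Delta\in C^1$ \emph{admissible} if $\Delta(0)=0$ and the kernel $\Delta(t)+\Delta(s)-\Delta(|t-s|)$ is non-negative definite.

\begin{defi}[\textsc{mkz} dynamics]\label{def:mkz}
For admissible $\Delta$, let $z$ be the continuous centered Gaussian process with $z_0=0$ and $\E(z_t-z_s)^2=\vartheta\Delta(|t-s|)$. The \emph{gap process} started at $h\in\R$ is the solution of
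\begin{equation}\label{eq:gap}
y^h_t=h+z_t+\frac\vartheta2\int_0^t\dot\Delta(t-s)\big[1+f(y^h_s)\big]\,ds ,
\end{equation}
and the \emph{memory kernel} is
\begin{equation}\label{eq:M}
M_\Delta(t):=\varphi\int_\R e^{h}g(h)\,f(h)\,\E f(y^h_t)\,dh .
\end{equation}
We say that $\Delta$ solves the \textsc{mkz} equations if
\begin{equation}\label{eq:mkz}
\dot\Delta(t)+\int_0^tM_\Delta(t-s)\dot\Delta(s)\,ds=2 .
\end{equation}
\end{defi}

\begin{remark}[Langevin form]
Given \eqref{eq:mkz}, equation \eqref{eq:gap} is the integrated form of
\[
\vartheta^{-1}\big(\dot y+M_\Delta*\dot y\big)=1-v'(y)+\Xi,
\]
with Gaussian noise $\Xi$ of covariance $\vartheta^{-1}[2\delta(t-s)+M_\Delta(|t-s|)]$. Up to the choice of units, this is how the equations are written in \cite{MKZ,MSZ,RLG2}.
\end{remark}

\begin{prop}\label{prop:wp}
The \textsc{mkz} equations have an admissible solution $\Delta$ on $[0,\infty)$, and it is the only one on any interval $[0,T]$. Both $\dot\Delta$ and $M_\Delta$ are completely monotone.
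\end{prop}

Let $\PP_{\rm G}$ be the joint law of the disorder, of a sample $\bx(0)$ from $\mu_\bA$, and of the dynamics. With $\Delta$ as in Proposition \ref{prop:wp}, set
\begin{equation}\label{eq:err}
\err_T:=\sup_{s,t\le T}\Big|\frac1d|u_1(t)-u_1(s)|^2-\Delta(|t-s|)\Big| .
\end{equation}
Our first main result is that this error vanishes.

\begin{theo}\label{thm:main}
Assume \eqref{eq:v}. For both models, every $\varphi>0$ and every $T<\infty$,
\[
\lim_{d\to\infty}\limsup_{N\to\infty}\E_{\rm G}[\err_T]=0 .
\]
\end{theo}

By exchangeability, the same limit holds for the mean square displacement of the liquid averaged over all particles.

\subsection{Diffusion, caging and the dynamical transition}
Let $p_D$ be the centered Gaussian density of variance $D$, and let $g_D:=g*p_D$, $g_0:=g$. Define
\begin{equation}\label{eq:F}
\cF(D):=\int_\R e^{x-D/2}\,\frac{g_D'(x)^2}{g_D(x)}\,dx,\qquad
\pd:=\frac{\vartheta}{\max_{D>0}D\cF(D)} .
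\end{equation}
By Lemma \ref{lem:F} the maximum is attained and $0<\pd<\infty$. The replica equation for the cage,
\begin{equation}\label{eq:cage}
\varphi\,D\cF(D)=\vartheta ,
\end{equation}
has a root if and only if $\varphi\ge\pd$. In that case $D_\star>0$ denotes its smallest root. Our second main result shows that the dynamics arrests exactly at $\pd$, and selects $D_\star$.

\begin{theo}\label{thm:trans}
Let $\Delta$ be the solution of the \textsc{mkz} equations and let $M=M_\Delta$.

\noindent
(a). If $\varphi<\pd$, then $\int_0^\infty M<\infty$ and
\begin{equation}\label{eq:D}
\sD(\varphi):=\lim_{t\to\infty}\frac{\Delta(t)}{2t}=\Big(1+\int_0^\infty M(t)\,dt\Big)^{-1}>0 .
\end{equation}
Moreover, $\sD(\varphi)\to0$ as $\varphi\uparrow\pd$.

\noindent
(b). If $\varphi\ge\pd$, then $\Delta(t)\uparrow 2D_\star/\vartheta$ and $M(t)\downarrow\vartheta/D_\star$ as $t\to\infty$.
\end{theo}

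The transition is thus discontinuous, since the cage is already finite at $\pd$. One consequence does not depend on taking $t\to\infty$ last.

\begin{cor}\label{cor:D}
The self-diffusion constant $\sD_{N,d}:=\lim_{t\to\infty}\E_{\rm G}|u_1(t)|^2/(2dt)$ exists, and
$\limsup_{d}\limsup_{N}\sD_{N,d}$ is at most $\sD(\varphi)$ for $\varphi<\pd$, and is zero for $\varphi\ge\pd$.
\end{cor}

\begin{remark}[scope]
For the hard core $g=\mathbf 1_{(0,\infty)}$, formula \eqref{eq:F} gives the known values $\pd\approx4.807$ for $\vartheta=2$ \cite{PZ} and $\pd\approx2.403$ for $\vartheta=1$ \cite{RLG1}. Our theorems require \eqref{eq:v} and do not cover hard cores. The equations with $\vartheta=2$ are also predicted for the liquid branch of the system without shifts, $\bA=0$. We do not treat that system, whose Gibbs measure is not known to be a liquid at these densities. The Lorentz gas involves no such modification of Euclidean geometry.
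\end{remark}

\subsection{Organization}
Section \ref{sec:red} reduces Theorem \ref{thm:main} to Theorem \ref{thm:cond}, about conditioned disorder, and outlines the proof of the latter. Section \ref{sec:long} proves Proposition \ref{prop:wp}, Theorem \ref{thm:trans} and Corollary \ref{cor:D}. The a-priori bounds are in Section \ref{sec:apriori}, and Theorem \ref{thm:cond} is proved in Section \ref{sec:cav}. Section \ref{sec:uniq}, which uses no other section, contains the continuity and uniqueness results for the limiting equations. Appendix \ref{sec:app} justifies the conditioning.

\section{Proof of Theorem \ref{thm:main}: reduction, challenges and key-steps}\label{sec:red}

\subsection{Reduction to conditioned disorder}
Let $\PP$ be the law with density $Z_\bA/\E Z_\bA$ relative to $\PP_{\rm G}$. Under $\PP$, the pair $(\bA,\bx(0))$ has density proportional to $\prod g(y_{ij}(0))$. This has two consequences.
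\begin{itemize}
\item Given $\bA$, the state $\bx(0)$ still has law $\mu_\bA$. The dynamics is therefore stationary and reversible.
\item Given $\bx(0)$, the vectors $r_{ij}(0)$ are i.i.d., with density proportional to $g(\sy(r))$ on $\T$.
\end{itemize}
The displacements depend only on the $r_{ij}(0)$ and on the noise. As far as they are concerned, $\PP$ describes a fixed starting point in an explicitly conditioned disorder. This law is known as planted, and is used for simulating the liquid in \cite{MK,CJPZ}. The next lemma plays the role of the transfer principle of \cite{DS24}.

\begin{lem}\label{lem:tv}
For fixed $d$ and $\varphi$, the total variation distance between $\PP$ and $\PP_{\rm G}$ tends to zero as $N\to\infty$.
\end{lem}

\begin{theo}\label{thm:cond}
Let $d\to\infty$, with any $N=N_d$ for which $L\ge8$ in \eqref{eq:density}. Then $\E[\err_T]\to0$. Further, for each $h\in\R$, the law of $y_{12}(\cdot)$ under $\PP$ given $y_{12}(0)=h$ converges weakly to that of $y^h$.
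\end{theo}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:rev}(a), $\err_T$ has uniformly bounded second moment under both laws. Lemma \ref{lem:tv} thus gives $\E_{\rm G}[\err_T]-\E[\err_T]\to0$ as $N\to\infty$. Since the sequence $N_d$ in Theorem \ref{thm:cond} is arbitrary, $\sup_N\E[\err_T]\to0$ as $d\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cond}: challenges and key-steps}
The disorder is not Gaussian. Also, $N$ is super-exponential in $d$, so rare crowded particles rule out a uniform Lipschitz bound on the drift. We avoid stability estimates for the particle system altogether. As in \cite{BDG,DS25}, we follow the correlation and integrated response, here those of a single particle:
\begin{equation}\label{eq:Gamma}
C_i(t,s):=\frac1d\,u_i(t)\cdot u_i(s),\qquad \chi_i(t,s):=\frac1d\,u_i(t)\cdot W_i(s),\qquad \Gamma_i:=(C_i,\chi_i).
\end{equation}
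The proof has four steps.

\smallskip\noindent
(a). Switch off the force within one pair. Under the conditioned law, the initial direction of that pair is then independent of all displacements, so their projections on it are Gaussian. Girsanov's theorem restores the force.

\noindent
(b). Sum over the neighbors of a particle, to get equations which every limit point of $\Gamma_1$ satisfies almost surely.

\noindent
(c). Show by a Gronwall argument that such a limit point is non-random.

\noindent
(d). Use reversibility to obtain the fluctuation-dissipation relation, and with it \eqref{eq:mkz}.

\smallskip
Step (a) is a rigorous form of the two-particle cavity picture of \cite{Sz,AMZ,LBRS}. For Theorem \ref{thm:trans} we borrow the iteration over completely monotone kernels from \cite{GS}. The new difficulty there is that \eqref{eq:M} is not explicit. We overcome it by realizing the gap process inside a reversible diffusion, and comparing its Dirichlet form with a Gaussian one.

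\subsection{Notational conventions}
The letter $c$ denotes finite constants that may change from line to line. They may depend on $v,\varphi,T$, but outside Appendix \ref{sec:app} not on $d$ or $N$. We write $\widehat M(\lambda)=\int_0^\infty e^{-\lambda t}M(t)dt$, and $\Rightarrow$ for convergence in law, with the uniform topology on spaces of continuous functions. Kernels $R(t,s)$ and $\sK(t,s)$ vanish for $s>t$. The distinguished pair is $(1,2)$, with $e:=n_{12}(0)$ and $U:=u_1-u_2$. In Section \ref{sec:cav}, a prime on a limiting object indicates that it belongs to particle $2$; in the Lorentz gas all such objects are zero.

\section{Complete monotonicity, diffusion and caging}\label{sec:long}

\subsection{The memory kernel}
Completing squares shows that, for $D>0$,
\begin{equation}\label{eq:kernel}
e^hp_{2D}(y-h-D)=\int e^{x-D/2}p_D(x-h)p_D(x-y)\,dx=e^{-D/4}e^{(h+y)/2}p_{2D}(y-h).
\end{equation}
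Hence, by Young's inequality,
\begin{equation}\label{eq:young}
\iint g'(h)g'(y)\,e^hp_{2D}(y-h-D)\,dh\,dy\le e^{-D/4}\int e^hg'(h)^2dh .
\end{equation}

\begin{lem}\label{lem:F}
The function $\cF$ is positive and non-increasing on $[0,\infty)$, continuous on $(0,\infty)$, and $\cF(D)\le ce^{-D/4}$.
\end{lem}
\begin{proof}
Continuity follows by dominated convergence, and positivity from $g'\not\equiv0$. The upper bound follows from $g_D\ge\min g$, $g_D'=g'*p_D$ and \eqref{eq:kernel}--\eqref{eq:young}.

Consider the measure $e^yg(y)p_D(y-x_0)\,dy\,dx_0$. Its $x_0$-marginal has density $e^{x_0+D/2}g_D(x_0+D)$, and the conditional mean of $f(y)$ given $x_0$ is
\begin{equation}\label{eq:fbar}
\bar f(x_0)=\frac{g_D'}{g_D}(x_0+D).
\end{equation}
Thus $\cF(D)$ is the squared $L^2$ norm of $\bar f$. Increasing $D$ adds independent noise to $x_0$, so monotonicity is Jensen's inequality.
\end{proof}

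Let $\cB$ be the set of functions with $\Delta(0)=0$ and $\dot\Delta(t)=2\int e^{-\omega t}\sigma(d\omega)$ for some probability measure $\sigma$ on $[0,\infty)$. They are concave. They are also admissible, being mixtures of the mean square increments of Brownian and stationary Ornstein--Uhlenbeck processes.

\begin{lem}\label{lem:mem}
Let $\Delta\in\cB$.

\noindent
(a). $M_\Delta$ is completely monotone, with $M_\Delta(0)=\varphi\cF(0)$.

\noindent
(b). $\widehat M_\Delta(\lambda)\le c\int_0^\infty e^{-\lambda t-\vartheta\Delta(t)/8}\,dt$ for all $\lambda>0$.

\noindent
(c). If $D:=\frac\vartheta2\Delta(\infty)$ is finite, then $M_\Delta(\infty)=\varphi\cF(D)$.
\end{lem}
\begin{proof}
Suppose first that $\sigma$ consists of finitely many atoms: masses $a_k>0$ at $\omega_k>0$ for $1\le k\le n$, and mass $a_0\ge0$ at $\omega_0=0$. With standard Brownian motions $B_k$, consider
\begin{equation}\label{eq:embed}
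dx_k=-\omega_kx_k\,dt+\vartheta a_k\big[1+f(y)\big]dt+\sqrt{2\vartheta a_k}\,dB_k,\qquad y:=\sum_{k=0}^nx_k .
\end{equation}
The drift is Lipschitz. The semigroup $P_t=e^{t\mathcal L}$ of this diffusion is symmetric for the $\sigma$-finite measure
\[
\pi(dx):=e^yg(y)\,dx_0\prod_{k\ge1}p_{\vartheta a_k/\omega_k}(x_k)\,dx_k ,
\]
with Dirichlet form $\int\sum_k\vartheta a_k(\partial_k\phi)^2d\pi$. Under $\pi$, the variable $y$ has density $e^hg(h)$, and given $y$ the $(x_k)_{k\ge1}$ are independent centered Gaussians.

Solve the linear part of \eqref{eq:embed} and sum over $k$. Since $\sum_k\vartheta a_ke^{-\omega_kt}=\frac\vartheta2\dot\Delta(t)$, we find that given $y_0=h$ the process $y_t$ satisfies \eqref{eq:gap}. Here $z$ is a sum of increments of stationary Ornstein--Uhlenbeck processes and a Brownian motion, and has the required covariance. Therefore
\[
M_\Delta(t)=\varphi\,\big(f(y),P_tf(y)\big)_\pi ,
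\]
and the spectral theorem gives (a).

The space $C_c^\infty$ is a core for $\mathcal L$ (see \cite[Section 3.2]{BGL}, applied at each fixed $x_0$ if $a_0=0$). So for $\psi\in L^2(\pi)$,
\[
\big(\psi,(\lambda-\mathcal L)^{-1}\psi\big)_\pi=\sup_{\phi\in C_c^\infty}\int\Big[2\psi\phi-\lambda\phi^2-\sum_k\vartheta a_k(\partial_k\phi)^2\Big]d\pi .
\]
Let the superscript $0$ refer to the same objects for $v=0$. Then $\pi=g(y)\pi^0$. Bounding $g$ below in the two negative terms yields
\begin{equation}\label{eq:compare}
\big(\psi,(\lambda-\mathcal L)^{-1}\psi\big)_\pi\le\frac1{\min g}\big(g\psi,(\lambda-\mathcal L^0)^{-1}g\psi\big)_{\pi^0}.
\end{equation}
Take $\psi=f(y)$, so that $g\psi=g'(y)$. When $v=0$, the increment $y_t-h$ is Gaussian with mean $\frac\vartheta2\Delta(t)$ and variance $\vartheta\Delta(t)$. Part (b) thus follows from \eqref{eq:young} and \eqref{eq:compare}.

If $\Delta(\infty)<\infty$, then $a_0=0$, the coordinate $x_0$ does not move, and $D=\sum_{k\ge1}\vartheta a_k/\omega_k$. Put $\psi=f(y)-\bar f(x_0)$, with $\bar f$ of \eqref{eq:fbar}. Then
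\[
M_\Delta(t)=\varphi\cF(D)+\varphi\,(\psi,P_t\psi)_\pi .
\]
Under $\pi^0$ and given $x_0$, the function $g\psi$ has mean zero, while $y_t$ is a stationary Gaussian process of correlation $1-\Delta(t)/\Delta(\infty)\ge0$. Expanding in Hermite polynomials,
\[
(g\psi,P^0_tg\psi)_{\pi^0}\le\Big(1-\frac{\Delta(t)}{\Delta(\infty)}\Big)\|g\psi\|^2_{\pi^0},\qquad \|g\psi\|^2_{\pi^0}\le(\max g)\,\cF(0).
\]
Combined with \eqref{eq:compare}, this gives
\begin{equation}\label{eq:sandwich}
0\le\lambda\widehat M_\Delta(\lambda)-\varphi\cF(D)\le c\lambda\int_0^\infty e^{-\lambda t}\Big(1-\frac{\Delta(t)}{\Delta(\infty)}\Big)dt .
\end{equation}

For general $\sigma$, partition $[0,n)$ into intervals of length $1/n$ and add the interval $[n,\infty)$. Move the mass of each interval to its harmonic mean under $\sigma$. This preserves $\Delta(\infty)=2\int\omega^{-1}d\sigma$, and the resulting $\dot\Delta_n$ converge locally uniformly to $\dot\Delta$. By Lemma \ref{lem:uniq}(a), also $M_{\Delta_n}\to M_\Delta$ locally uniformly. The constants above do not depend on $\sigma$, so (a), (b) and \eqref{eq:sandwich} pass to the limit. Letting $\lambda\downarrow0$ in \eqref{eq:sandwich} proves (c).
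\end{proof}

\subsection{Proofs of Proposition \ref{prop:wp}, Theorem \ref{thm:trans} and Corollary \ref{cor:D}}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Uniqueness is Lemma \ref{lem:uniq}(b). For existence, let $\cM$ be the set of continuous, completely monotone $M$ on $[0,\infty)$ with $M(0)\le\varphi\cF(0)$. For $M\in\cM$ let $\Delta[M]$ solve the linear equation $\dot\Delta+M*\dot\Delta=2$, $\Delta(0)=0$. Then
\begin{equation}\label{eq:laplace}
\widehat{\dot\Delta}(\lambda)=\frac{2}{\lambda\,(1+\widehat M(\lambda))}.
\end{equation}
The denominator is a complete Bernstein function. The reciprocal of a non-zero complete Bernstein function is a Stieltjes function \cite[Theorem 7.3]{SSV}, that is, of the form $b+\int(\lambda+\omega)^{-1}\sigma(d\omega)$ with $b\ge0$ and a measure $\sigma$ on $[0,\infty)$. Letting $\lambda\to\infty$ shows that here $b=0$ and $\sigma$ has mass one. Hence $\Delta[M]\in\cB$. Letting $\lambda\downarrow0$ in \eqref{eq:laplace},
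\begin{equation}\label{eq:tauber}
\Delta(\infty)=\frac2{M(\infty)},\qquad \dot\Delta(\infty)=\frac{2}{1+\int_0^\infty M}.
\end{equation}

By Lemma \ref{lem:mem}(a), the map $\mathcal TM:=M_{\Delta[M]}$ sends $\cM$ into itself. Since $0\le\dot\Delta\le2$, Gronwall's inequality and Lemma \ref{lem:uniq}(a) give, for $t\le T$,
\[
\sup_{[0,t]}|\mathcal TM-\mathcal T\widetilde M|\le c\sup_{[0,t]}\big|\dot\Delta[M]-\dot\Delta[\widetilde M]\big|\le c\int_0^t|M-\widetilde M| .
\]
The iterates $\mathcal T^kM^{(0)}$ of the constant $M^{(0)}\equiv\varphi\cF(0)$ therefore converge locally uniformly to a fixed point $M\in\cM$. The function $\Delta[M]$ solves \eqref{eq:mkz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
By \eqref{eq:tauber} and Lemma \ref{lem:mem}(c), any $M\in\cM$ with $M(\infty)>0$ satisfies
\begin{equation}\label{eq:static}
(\mathcal TM)(\infty)=\varphi\,\cF\big(\vartheta/M(\infty)\big).
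\end{equation}
Applied to the fixed point, this shows that if $M(\infty)>0$ then $\vartheta/M(\infty)$ is a root of \eqref{eq:cage}.

\smallskip\noindent
(b). Set $M_\star:=\vartheta/D_\star=\varphi\cF(D_\star)$. As $\cF$ is non-increasing, $M^{(0)}\ge M_\star$. By \eqref{eq:static} and the same monotonicity, the property $M\ge M_\star$ on $[0,\infty)$ is preserved by $\mathcal T$. It thus holds for the fixed point. So $\vartheta/M(\infty)$ is a root of \eqref{eq:cage} which is at most $D_\star$, and hence equals $D_\star$. The value of $\Delta(\infty)$ is read from \eqref{eq:tauber}.

\smallskip\noindent
(a). Now \eqref{eq:cage} has no root, so $M(\infty)=0$ and $\Delta(\infty)=\infty$. Fix $\lambda>0$ and put $m:=1+\widehat M(\lambda)$ and $a:=\vartheta/16$. By concavity and \eqref{eq:laplace},
\[
\Delta(1/\lambda)\ge\int_0^\infty\lambda e^{-\lambda t}\Delta(t)\,dt=\frac2{\lambda m},\qquad\hbox{and so}\qquad \Delta(t)\ge\frac2m\,(t\wedge\lambda^{-1}).
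\]
Consequently,
\[
\int_0^\infty e^{-\lambda t-a\Delta(t)}dt\le\frac m{2a}+\frac1\lambda e^{-2a/(\lambda m)}\le\frac ma .
\]
Splitting the integral in Lemma \ref{lem:mem}(b) at a time $\tau$, we obtain
\[
m\le1+c\tau+\frac ca\,e^{-a\Delta(\tau)}\,m .
\]
Choose $\tau$, independently of $\lambda$, so that the coefficient of $m$ on the right is at most $1/2$. Then $m\le2(1+c\tau)$ for all $\lambda>0$. Thus $M$ is integrable, and \eqref{eq:D} follows from \eqref{eq:tauber}.

Finally, concavity gives $\sD(\varphi)\le\Delta(t)/(2t)$ for every $t$. By Lemma \ref{lem:uniq}(b) and part (b), it follows that $\limsup_{\varphi\uparrow\pd}\sD(\varphi)\le D_\star(\pd)/(\vartheta t)$. Let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
By \eqref{eq:gk} and \eqref{eq:sde}, the second derivative of $\E_{\rm G}|u_1(t)|^2$ is $-2\E_{\rm G}[F_1(t)\cdot F_1(0)]$. This is non-positive by reversibility. So $\E_{\rm G}|u_1(t)|^2/(2dt)$ decreases to a limit $\sD_{N,d}$. Theorem \ref{thm:main} now bounds $\limsup_d\limsup_N\sD_{N,d}$ by $\Delta(t)/(2t)$ for each $t$, and Theorem \ref{thm:trans} concludes the proof.
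\end{proof}

\section{Reversibility, the cavity and a-priori bounds}\label{sec:apriori}

We begin with consequences of reversibility. Part (a) below is the forward-backward decomposition of Lyons and Zheng \cite{LZ}.

\begin{lem}\label{lem:rev}
The following hold under $\PP$ and under $\PP_{\rm G}$.

\noindent
(a). There is a family $(\bar W_i)$, with the same law as $(W_i)$, such that for $s\le t\le T$,
\begin{equation}\label{eq:lz}
2\big[u_i(t)-u_i(s)\big]=\big[W_i(t)-W_i(s)\big]-\big[\bar W_i(T-s)-\bar W_i(T-t)\big].
\end{equation}
In particular, $\E(|u_i(t)-u_i(s)|^2/d)^p\le c_p|t-s|^p$, and all moments of $\sup_{t\le T}|u_i(t)|^2/d$ are bounded.

\noindent
(b). For $s\le t$,
\begin{align}
\E[u_1(t)\cdot W_1(s)]&=\E|u_1(t)|^2-\E|u_1(t-s)|^2,\label{eq:fdt}\\
\E|u_1(t)|^2&=2dt-2\int_0^t\E[u_1(\tau)\cdot F_1(0)]\,d\tau .\label{eq:gk}
\end{align}
\end{lem}
\begin{proof}
Given $\bA$, the path $\bx(T-\cdot)$ has the law of $\bx(\cdot)$, so it satisfies \eqref{eq:sde} with some noise $\bar W$. The two equations contain the same integral $\int_s^tF_i$. Subtracting them gives \eqref{eq:lz}.

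Reversing time on $[0,t]$ changes the sign of $u_1(t)$, preserves $\int_0^tF_1$, and exchanges $F_1(0)$ with $F_1(t)$. Hence $\E[u_1(t)\cdot\int_0^tF_1]=0$, which is \eqref{eq:fdt} at $s=t$. For $s<t$, use that $u_1(s)$ is independent of $W_1(t)-W_1(s)$, together with stationarity, to get
\[
\E\big[u_1(t)\cdot(W_1(t)-W_1(s))\big]=\E[u_1(t-s)\cdot W_1(t-s)] .
\]
This proves \eqref{eq:fdt}. The same reversal gives $\E[u_1(t)\cdot F_1(t)]=-\E[u_1(t)\cdot F_1(0)]$, and It\^o's formula yields \eqref{eq:gk}.
\end{proof}

For the rest of this section and the next, $d\to\infty$ as in Theorem \ref{thm:cond}. Note that $N/d\ge\varphi4^d$. The average of $g(\sy(\cdot))$ over $\T$ is $1+O(d/N)$. Using polar coordinates, \eqref{eq:density} and $(1+h/d)^{d-1}\to e^h$, we thus have, uniformly over bounded $h$,
\begin{equation}\label{eq:palm}
\frac{N-1}d\,\PP\big(y_{12}(0)\in dh\big)=(1+o(1))\,\varphi\,e^hg(h)\,dh .
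\end{equation}

Let $\Q$ be the \emph{cavity law}. It has the same initial vectors $r_{ij}(0)$ as $\PP$, but the force within the pair $(1,2)$ is removed from \eqref{eq:sde}. Viewing $W_i$ as the path functional defined by \eqref{eq:sde}, the driving noise under $\Q$ is
\[
W_1^\circ:=W_1+\int_0^\cdot f(y_{12})n_{12}\,ds,\qquad W_2^\circ:=W_2-\int_0^\cdot f(y_{12})n_{12}\,ds,
\]
and $W_j^\circ:=W_j$ otherwise. In the Lorentz gas we keep $W_2^\circ=0$. Under $\Q$ the vector $r_{12}(0)$ is independent of $(u,W^\circ)$. The latter is the conditioned dynamics for the Hamiltonian without the pair $(1,2)$, so Lemma \ref{lem:rev}(a) applies to it. By Girsanov's theorem, on $[0,T]$,
\begin{equation}\label{eq:girs}
\frac{d\PP}{d\Q}=\cE:=\exp\Big(\frac12\int_0^Tf(y_{12})\,n_{12}\cdot d(W^\circ_1-W^\circ_2)-\frac\vartheta4\int_0^Tf(y_{12})^2ds\Big).
\end{equation}
Let $\PP^h$ and $\Q^h$ be these laws conditioned on $y_{12}(0)=h$. Then $d\PP^h/d\Q^h=\cE$, and since $f$ is bounded, all moments of $\cE$ under $\Q^h$ are uniformly bounded. Under $\Q^h$ the direction $e$ is uniform on the unit sphere and independent of $(u,W^\circ)$. Since $|W_i^\circ-W_i|\le c$, using $W^\circ_i$ in \eqref{eq:Gamma} changes $\Gamma_i$ by $o(1)$ in probability. We make this replacement freely.

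\begin{lem}\label{lem:cav}
The total variation distance between $\PP$ and $\Q$ tends to zero. Under $\Q$, we have $\frac1d\,\zeta_1\cdot\zeta_2\to0$ in probability, whenever $\zeta_1\in\{u_1(t),W_1^\circ(t)\}$ and $\zeta_2\in\{u_2(s),W^\circ_2(s)\}$.
\end{lem}
\begin{proof}
By stationarity and \eqref{eq:palm},
\[
\E\log\cE=\frac{\vartheta T}4\,\E f(y_{12}(0))^2\le \frac{c\,d}N .
\]
The first claim follows by Pinsker's inequality. It then suffices to prove the second under $\PP$, with $W$ in place of $W^\circ$, and only for the liquid.

For $N>d$, the operator norm of the Gaussian sample covariance $\frac1{N-1}\sum_{j\ge2}W_j(s)W_j(s)^\top$ has bounded second moment. Exchangeability of $j=2,\ldots,N$ therefore gives
\[
\E(\zeta_1\cdot W_2(s))^2\le c\,\big(\E|\zeta_1|^4\big)^{1/2}\le c\,d .
\]
The same bound holds for $\bar W_2$, hence by \eqref{eq:lz} for $u_2$.
\end{proof}

Given $y_{12}(0)=h$, we have $r_{12}(t)=(1+h/d)e+U(t)/d$. For $|h|\le d/2$, elementary geometry yields
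\begin{equation}\label{eq:geom}
|n_{12}(t)-e|\le c\,\frac{|U(t)|}d,\qquad |y_{12}(t)-h|\le|e\cdot U(t)|+\frac{|U(t)|^2}d .
\end{equation}
Further, as long as $h$, $e\cdot U(t)$ and $|U(t)|^2/d$ stay bounded,
\begin{equation}\label{eq:expand}
y_{12}(t)=h+e\cdot U(t)+\frac{|U(t)|^2}{2d}+O(1/d).
\end{equation}

\begin{lem}\label{lem:tail}
Let $s,t\le T$ and $\zeta\in\{u_1(s),W_1(s)\}$.

\noindent
(a). Under $\PP^h$, all moments of $|\zeta|^2/d$, $n_{12}(t)\cdot\zeta$ and $y_{12}(t)$ are bounded, uniformly over bounded $h$.

\noindent
(b). With $c$ independent of $k\ge1$,
\[
\frac Nd\,\E\Big[\,\big|f(y_{12}(t))\,n_{12}(t)\cdot\zeta\big|\,;\ |y_{12}(0)|>k\Big]\le\frac ck .
\]
\end{lem}
\begin{proof}
(a). For uniform $e$ and fixed $x\in\R^d$, we have $\E|e\cdot x|^{2p}\le c_p(|x|^2/d)^p$. The bounds thus hold under $\Q^h$, by Lemma \ref{lem:rev}(a) and \eqref{eq:geom}. They transfer to $\PP^h$ by Cauchy--Schwarz and the moment bound on $\cE$.

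(b). Condition on $y_{12}(t)=h\in[-\ell,\ell]$. Seen from time $t$, the future and the reversed past each have law $\PP^h$, with $e=n_{12}(t)$. On a sub-interval of $[0,t]$, the increments of $u_1$ and of $\int F_1$, hence also those of $W_1$, are linear combinations of increments of the displacement and noise of the reversed path. By part (a), $n_{12}(t)\cdot\zeta$ and $y_{12}(0)$ therefore have bounded conditional second moments. The inequalities of Cauchy--Schwarz and Chebyshev bound the conditional expectation in question by $c/k$. Finally, $\frac Nd\PP(|y_{12}(t)|\le\ell)\le c$ by stationarity and \eqref{eq:palm}.
\end{proof}

\section{Proof of Theorem \ref{thm:cond}}\label{sec:cav}

By Lemma \ref{lem:rev}(a) and Kolmogorov's criterion, $(\Gamma_1,\Gamma_2)$ is tight under $\Q$. Pass to a subsequence along which
\[
(\Gamma_1,\Gamma_2)\Rightarrow(\Gamma,\Gamma'),\qquad \Gamma=(C,\chi),\quad \Gamma'=(C',\chi').
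\]
By Lemma \ref{lem:cav} the same convergence holds under $\PP$. For the liquid, $\Gamma$ and $\Gamma'$ have the same law. We do not need them to be independent.

We record some properties of the limit. Since $W_1(t)\cdot W_1(s)/d\to2(t\wedge s)$, identity \eqref{eq:lz} gives almost surely
\[
C(t,t)\le2t,\qquad C(t,t)-2C(t,s)+C(s,s)\le2|t-s| .
\]
Since $u_1(t)$ is independent of later increments of $W_1$, also $\chi(t,s)=\chi(t,t)$ for $s\ge t$. Limits of Gram matrices are non-negative definite. So, given $\Gamma$, there is a continuous centered Gaussian pair $(w,b)$ with
\begin{equation}\label{eq:wb}
\E w_tw_s=C(t,s),\qquad \E w_tb_s=\chi(t,s),\qquad \E b_tb_s=2(t\wedge s).
\end{equation}
Projecting $w_t$ on the Brownian motion $b$, we can write
\begin{equation}\label{eq:R}
w_t=\int_0^tR(t,s)\,db_s+\eta_t,\qquad \chi(t,s)=2\int_0^sR(t,r)\,dr,\qquad \int_0^tR(t,r)^2dr\le T,
\end{equation}
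where $\eta$ is independent of $b$ given $\Gamma$. Both summands of $w$ have continuous versions, and $t\mapsto R(t,\cdot)$ is continuous in $L^2$.

Given $(\Gamma,\Gamma')$, let $(w',b')$ be an independent pair defined in the same way from $\Gamma'$. Let $y$ solve
\begin{equation}\label{eq:y}
y_t=h+\tfrac12\big[C(t,t)+C'(t,t)\big]+w_t+w'_t+\int_0^t(R+R')(t,s)f(y_s)\,ds ,
\end{equation}
and set
\[
X_t:=w_t+\int_0^tR(t,s)f(y_s)\,ds .
\]

\subsection{Step (a): the limit of one pair}
\begin{prop}\label{prop:pair}
For each $h$, under $\PP^h$,
\[
\big(\Gamma_1,\ y_{12},\ e\cdot u_1,\ e\cdot W_1\big)\Rightarrow(\Gamma,\,y,\,X,\,b).
\]
Jointly with this, for fixed $s$ and $t$,
\begin{equation}\label{eq:ndot}
n_{12}(t)\cdot u_1(s)\Rightarrow X_s+C(t,s),\qquad n_{12}(t)\cdot W_1(s)\Rightarrow b_s+\chi(t,s).
\end{equation}
\end{prop}
\begin{proof}
Work first under $\Q^h$. Write $e=G/|G|$ for a standard Gaussian vector $G$ independent of $(u,W^\circ)$, and note that $|G|/\sqrt d\to1$. Given the paths, their inner products with $G/\sqrt d$ are Gaussian, with covariance the normalized Gram matrix. The cross terms between the two particles vanish by Lemma \ref{lem:cav}, and tightness follows from Lemma \ref{lem:rev}(a). Hence, jointly with $(\Gamma_1,\Gamma_2)$,
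\[
\big(e\cdot u_1,\ e\cdot W^\circ_1,\ -e\cdot u_2,\ -e\cdot W_2^\circ\big)\Rightarrow(w,b,w',b').
\]
By \eqref{eq:expand}, also
\begin{equation}\label{eq:y0}
y_{12}\Rightarrow y^\circ:=h+\tfrac12\big[C(t,t)+C'(t,t)\big]+w_t+w_t' .
\end{equation}
Here the cross term $u_1(t)\cdot u_2(t)/d$ vanishes uniformly in $t$, being tight in the uniform norm.

By \eqref{eq:geom} and the It\^o isometry, replacing $n_{12}$ by $e$ in \eqref{eq:girs} changes the stochastic integral by $o(1)$ in $L^2$. Since $y_{12}$ is tight and $f$ is bounded and Lipschitz, that integral is approximated in $L^2$ by its Riemann sums, uniformly in $d$. So, jointly with the above,
\[
\cE\Rightarrow\cE_\infty:=\exp\Big(\frac12\int_0^Tf(y^\circ)\,d(b+b')-\frac\vartheta4\int_0^Tf(y^\circ)^2ds\Big).
\]
The last stochastic integral refers to the filtration of $(b,b')$, enlarged at time zero by $(\Gamma,\Gamma',\eta,\eta')$. By \eqref{eq:R}, $y^\circ$ is adapted to this filtration.

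As $\cE$ is uniformly integrable, the limit under $\PP^h$ is the limit under $\Q^h$ weighted by $\cE_\infty$. By Girsanov's theorem, under the weighted law $\tilde b:=b-\int f(y^\circ)ds$ is a Brownian motion of variance $2t$. For the liquid, so is $\tilde b':=b'-\int f(y^\circ)ds$. These are independent of each other and of $(\Gamma,\Gamma',\eta,\eta')$, whose law is unchanged. Moreover, $\tilde b$ is the limit of $e\cdot W_1$, and
\[
w_t=\tilde w_t+\int_0^tR(t,s)f(y^\circ_s)\,ds,\qquad \tilde w_t:=\int_0^tR(t,s)\,d\tilde b_s+\eta_t ,
\]
with the analogous identity for $w'$. Thus $(\tilde w,\tilde b,\tilde w',\tilde b')$ has the original Gaussian law, and \eqref{eq:y0} becomes \eqref{eq:y} for these processes. This proves the first claim.

For \eqref{eq:ndot}, insert $r_{12}(t)=(1+h/d)e+U(t)/d$ and use $|r_{12}(t)|\to1$. The terms involving $u_2$ vanish by Lemma \ref{lem:cav} and the moment bound on $\cE$.
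\end{proof}

\subsection{Step (b): equations for the limit points}
For a functional $\Psi$ of the limiting pair, write
\[
\langle\Psi\rangle:=\varphi\int_\R e^hg(h)\,\E[\Psi\,|\,\Gamma]\,dh ,
\]
where the conditional expectation also averages over $\Gamma'$. Let $Dy_t[x]$ be the derivative of the solution of \eqref{eq:y} when a small multiple of the bounded function $x$ is added to its right side. Define
\begin{equation}\label{eq:AM}
(\cA x)(t):=\big\langle f'(y_t)\,Dy_t[x]+f(y_t)\,x(t)\big\rangle,\qquad \sM(t,s):=\big\langle f(y_t)f(y_s)\big\rangle .
\end{equation}
By Lemma \ref{lem:lip}, $|\sM|\le c$ and $|(\cA x)(t)|\le c\sup_{[0,t]}|x|$. Hence
\begin{equation}\label{eq:green}
\sG(t,s)=\mathbf 1_{\{t\ge s\}}+\int_0^t\big(\cA\,\sG(\cdot,s)\big)(\tau)\,d\tau
\end{equation}
has a unique bounded solution, which vanishes for $t<s$ and satisfies $|\sG|\le c$. For integrable $\psi$, the unique bounded solution of $x(t)=\int_0^t(\psi+\cA x)$ is $x(t)=\int_0^t\sG(t,s)\psi(s)ds$.

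\begin{prop}\label{prop:closed}
Almost surely we may take $R=\sG$, and for all $s,t\le T$,
\begin{equation}\label{eq:C}
C(t,s)=2\int_0^{t\wedge s}R(t,r)R(s,r)\,dr+\int_0^t\!\!\int_0^sR(t,r)\,\sM(r,r')\,R(s,r')\,dr'dr .
\end{equation}
\end{prop}
\begin{proof}
Let $\phi$ be a bounded continuous function of $\Gamma_1$. By \eqref{eq:sde} and the exchangeability of $j=2,\ldots,N$,
\[
\E\Big[\phi(\Gamma_1)\big(C_1(t,s)-\chi_1(s,t)\big)\Big]=\int_0^t\frac{N-1}d\,\E\Big[\phi(\Gamma_1)f(y_{12}(\tau))\,n_{12}(\tau)\cdot u_1(s)\Big]d\tau .
\]
On the event $|y_{12}(0)|\le k$ we apply \eqref{eq:palm} and Proposition \ref{prop:pair}, with uniform integrability supplied by Lemma \ref{lem:tail}(a). By Lemma \ref{lem:tail}(b), the complement contributes at most $c/k$. The limiting $h$-integral converges absolutely, because of \eqref{eq:contact}. Letting $d\to\infty$ and then $k\to\infty$, and using that $\phi$ is arbitrary, we get almost surely
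\begin{equation}\label{eq:C1}
C(t,s)=\chi(s,t)+\int_0^t\big\langle f(y_\tau)\,[X_s+C(\tau,s)]\big\rangle\,d\tau .
\end{equation}
The same argument, with $W_1(s)$ in place of $u_1(s)$, gives
\begin{equation}\label{eq:chi1}
\chi(t,s)=2(t\wedge s)+\int_0^t\big\langle f(y_\tau)\,[b_s+\chi(\tau,s)]\big\rangle\,d\tau .
\end{equation}
By continuity, both identities hold for all $s,t$ simultaneously.

Now integrate by parts in the Gaussian pair $(w,b)$, given $(\Gamma,\Gamma')$. In view of \eqref{eq:wb}, this replaces $f(y_\tau)w_s$ by $f'(y_\tau)Dy_\tau[C(\cdot,s)]$, and $f(y_\tau)b_s$ by $f'(y_\tau)Dy_\tau[\chi(\cdot,s)]$. So \eqref{eq:chi1} states that $x=\chi(\cdot,s)$ solves $x(t)=\int_0^t(\psi+\cA x)$ for $\psi=2\cdot\mathbf 1_{[0,s]}$. Hence $\chi(t,s)=2\int_0^s\sG(t,r)dr$, and comparing with \eqref{eq:R} we may take $R=\sG$.

Likewise, \eqref{eq:C1} is the same linear equation for $x=C(\cdot,s)$, now with
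\[
\psi(\tau)=2R(s,\tau)+\int_0^s\sM(\tau,r')R(s,r')\,dr' .
\]
Its solution is \eqref{eq:C}.
\end{proof}

\subsection{Step (c): the limit is non-random}
Let $(\widetilde\Gamma,\widetilde\Gamma')$ be an independent copy of $(\Gamma,\Gamma')$. Let $\delta(t)$ be the essential supremum of
\[
\sup_{s,s'\le t}|C(s,s')-\widetilde C(s,s')|+\sup_{s\le t}\int_0^s|R(s,r)-\widetilde R(s,r)|\,dr .
\]
The function $\delta$ is bounded and non-decreasing. It also bounds the corresponding distance between $\Gamma'$ and $\widetilde\Gamma'$, since these are either two independent copies of $\Gamma$ or both zero.

Apply Lemma \ref{lem:lip} to \eqref{eq:y}, integrate against $e^hg(h)dh$, and average over $(\Gamma',\widetilde\Gamma')$. We obtain almost surely, for almost every $t$ and all $s\le t$,
\[
\big|(\cA x-\widetilde\cA x)(t)\big|\le c\,\delta(t)\sup_{[0,t]}|x|,\qquad \big|\sM(t,s)-\widetilde\sM(t,s)\big|\le c\,\delta(t).
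\]
By \eqref{eq:green} and Gronwall's inequality, $|R(t,s)-\widetilde R(t,s)|\le c\int_0^t\delta$. By \eqref{eq:C}, the same bound holds for $|C-\widetilde C|$ on $[0,t]^2$. Thus $\delta(t)\le c\int_0^t\delta$, and so $\delta\equiv0$. That is, $\Gamma$ is non-random, and for the liquid $\Gamma'=\Gamma$.

\subsection{Step (d): fluctuation-dissipation}
Set $\Delta(t):=C(t,t)$. By Step (c) and uniform integrability, $\Gamma$ is also the limit of $\E\Gamma_1$. Stationarity and \eqref{eq:fdt} then give, for $s\le t$,
\[
C(t,s)=\tfrac12\big[\Delta(t)+\Delta(s)-\Delta(t-s)\big],\qquad 2\int_0^sR(t,r)\,dr=\Delta(t)-\Delta(t-s).
\]
As $R$ is bounded, $\Delta$ is Lipschitz, and $R(t,s)=\frac12\dot\Delta(t-s)$ for almost every $s\le t$. With these values, \eqref{eq:y} is precisely \eqref{eq:gap}.

The force $F_1(0)$ involves only pairs with $|y_{1j}(0)|\le\ell$. By \eqref{eq:palm}, Proposition \ref{prop:pair} and Lemma \ref{lem:tail}(a), we thus have, boundedly in $t\le T$,
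\[
\frac1d\,\E[u_1(t)\cdot F_1(0)]=\frac{N-1}d\,\E\big[f(y_{12}(0))\,e\cdot u_1(t)\big]\longrightarrow\big\langle f(h)X_t\big\rangle=\frac12\int_0^t\dot\Delta(t-s)M_\Delta(s)\,ds .
\]
Inserting this in \eqref{eq:gk} shows that \eqref{eq:mkz} holds for almost every $t$. A convolution of bounded functions is continuous, so $\Delta\in C^1$. Since $C$ is non-negative definite, $\Delta$ is an admissible solution on $[0,T]$.

By Lemma \ref{lem:uniq}(b), all subsequences have this same limit. Hence $\err_T\to0$ in probability, and by Lemma \ref{lem:rev}(a) also in $L^1$. The convergence of $y_{12}$ is contained in Proposition \ref{prop:pair}. \qed

\section{Limiting dynamics: continuity and uniqueness}\label{sec:uniq}

Both \eqref{eq:gap} and \eqref{eq:y} are of the form
\begin{equation}\label{eq:volt}
y_t=\phi_t+\int_0^t\sK(t,s)f(y_s)\,ds,\qquad \phi=h+m+z,
\end{equation}
where $m$ is non-random and $z$ is a continuous centered Gaussian process of covariance $\Sigma$. We say that the data $(m,\Sigma,\sK)$ are \emph{bounded by $B$} if $|m_t|$, $\Sigma(t,t)$ and $\int_0^t\sK(t,s)^2ds$ are at most $B$ for $t\le T$. For two sets of data let
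\[
\mathrm{dist}_t:=\sup_{s\le t}|m_s-\widetilde m_s|+\sup_{s,s'\le t}|\Sigma-\widetilde\Sigma|(s,s')+\sup_{s\le t}\int_0^s|\sK-\widetilde\sK|(s,r)\,dr .
\]

\begin{lem}\label{lem:lip}
For data bounded by $B$, equation \eqref{eq:volt} has a unique bounded solution. Let $s\le t\le T$ and $\sup_{[0,t]}|x|\le1$, and let $\Psi$ be one of
\[
f(y_t),\qquad f(y_t)f(y_s),\qquad f'(y_t)\,Dy_t[x].
\]
Then, with $c$ depending only on $v,T,B$,
\[
|\E\Psi|\le c\,e^{-h^2/c},\qquad |\E\Psi-\E\widetilde\Psi|\le c\,e^{-h^2/c}\,\mathrm{dist}_t .
\]
\end{lem}
\begin{proof}
By Cauchy--Schwarz and Gronwall's inequality for $a^2$, any bounded $a\ge0$ satisfies
\begin{equation}\label{eq:gron}
a(t)\le\alpha+\|f'\|_\infty\int_0^t|\sK(t,s)|\,a(s)\,ds\quad\forall t\le T\qquad\Longrightarrow\qquad\sup a\le c\,\alpha .
\end{equation}
The same estimate shows that Picard iteration converges, so \eqref{eq:volt} has a unique solution, which is smooth in $(\phi,\sK)$. Its derivatives in $\phi$ obey
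\begin{align*}
Dy_t&=\delta_t+\int_0^t\sK(t,s)f'(y_s)\,Dy_s\,ds,\\
D^2y_t&=\int_0^t\sK(t,s)\big[f''(y_s)\,Dy_s\otimes Dy_s+f'(y_s)\,D^2y_s\big]ds ,
\end{align*}
and the analogous equation at third order. Apply \eqref{eq:gron} successively to their total variation norms. It shows that, for $k\le3$, $D^ky_t$ is a signed measure on $[0,t]^k$ of total variation at most $c$. In the same way, the derivatives of $y_t$ and of $Dy_t[x]$ in the direction $\widetilde\sK-\sK$ are at most $c\,\mathrm{dist}_t$.

Consequently $\Psi$ is bounded by $c$, the measures $D\Psi$ and $D^2\Psi$ have total variation at most $c$, and the derivative of $\Psi$ in the direction $\widetilde\sK-\sK$ is at most $c\,\mathrm{dist}_t$. Each term in these quantities contains $f$ or one of its derivatives evaluated at $y_t$, so all of them vanish unless $|y_t|\le\ell$. Since $|y_t-h-z_t|\le c$,
\begin{equation}\label{eq:contact}
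\PP(|y_t|\le\ell)\le c\,e^{-h^2/c}.
\end{equation}
This proves the first bound.

For the second, interpolate $m$ and $\sK$ linearly in $\theta\in[0,1]$, and use the Gaussian process $\sqrt{1-\theta}\,z+\sqrt\theta\,\widetilde z$, with $z$ and $\widetilde z$ independent. The interpolated data are bounded by $B$. By Gaussian integration by parts,
\[
\frac d{d\theta}\E\Psi=\E\Big[D\Psi[\widetilde m-m]+\partial_\sK\Psi[\widetilde\sK-\sK]+\frac12\iint(\widetilde\Sigma-\Sigma)\,dD^2\Psi\Big].
\]
By the preceding bounds and \eqref{eq:contact}, this is at most $ce^{-h^2/c}\,\mathrm{dist}_t$ in absolute value.
\end{proof}

\begin{lem}\label{lem:uniq}
(a). If $\Delta$ and $\widetilde\Delta$ are admissible, with derivatives bounded by $B$ on $[0,T]$, then for $t\le T$,
\[
|M_\Delta(t)-M_{\widetilde\Delta}(t)|\le c\sup_{[0,t]}\big|\dot\Delta-\dot{\widetilde\Delta}\big| ,
\]
where $c$ may depend on $B$.

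\noindent
(b). Equation \eqref{eq:mkz} has at most one admissible solution on $[0,T]$. Solutions with $|\dot\Delta|\le2$ depend continuously on $\varphi$, uniformly on $[0,T]$.
\end{lem}
\begin{proof}
(a). Apply Lemma \ref{lem:lip} to $\Psi=f(y_t)$, with
\[
m=\tfrac\vartheta2\Delta,\qquad \Sigma(t,s)=\tfrac\vartheta2\big[\Delta(t)+\Delta(s)-\Delta(|t-s|)\big],\qquad \sK(t,s)=\tfrac\vartheta2\dot\Delta(t-s).
\]

(b). Let $\Delta$ and $\widetilde\Delta$ be solutions at densities $\varphi$ and $\widetilde\varphi$, and put $\delta(t):=\sup_{[0,t]}|\dot\Delta-\dot{\widetilde\Delta}|$. The kernel \eqref{eq:M} is bounded and is proportional to the density. Subtracting the two equations and using (a), we get
\[
\delta(t)\le c\,|\varphi-\widetilde\varphi|+c\int_0^t\delta(s)\,ds .
\]
Gronwall's inequality gives both claims.
\end{proof}

\appendix
\section{The conditioned disorder: Proof of Lemma \ref{lem:tv}}\label{sec:app}

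Here $d$ is fixed, constants may depend on it, and $L^d$ is proportional to $N$. The total variation distance equals $\frac12\E|Z_\bA/\E Z_\bA-1|$, so it suffices to prove that
\begin{equation}\label{eq:second}
\limsup_{N\to\infty}\frac{\E Z_\bA^2}{(\E Z_\bA)^2}\le1 .
\end{equation}
The function $q(r):=g(\sy(r))-1$ is bounded and vanishes for $|r|\ge2$. Its average $\bar q$ over $\T$ is therefore $O(1/N)$. For $A$ uniform on $\T$ and $x\in\T$, set
\[
\kappa(x):=\frac{\E[(1+q(A))(1+q(A+x))]}{(1+\bar q)^2}-1=\frac{\E[q(A)q(A+x)]-\bar q^{\,2}}{(1+\bar q)^2}.
\]
Then $\kappa$ is even and has average zero over $\T$, and
\begin{equation}\label{eq:kappa}
|\kappa(x)|\le\frac cN\,\mathbf 1_{\{|x|\le4\}}+\frac c{N^2}.
\end{equation}
Let $\xi_i$ be independent uniform points of $\T$. They represent the differences between two copies of the configuration.

For the Lorentz gas, the ratio in \eqref{eq:second} is $\E(1+\kappa(\xi_1))^{N-1}$. By \eqref{eq:kappa}, $N\kappa(\xi_1)$ is bounded and tends to zero in probability, which gives \eqref{eq:second}.

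For the liquid, the ratio is
\[
\E\prod_{i<j}\big(1+\kappa(\xi_i-\xi_j)\big)\le\E e^{S},\qquad S:=\sum_{i<j}\kappa(\xi_i-\xi_j).
\]
The terms of $S$ are centered and pairwise independent, so \eqref{eq:kappa} gives $\E S^2\le c/N$. It remains to bound $\E e^{2S}$.

Split $\T$ into at most $cN$ equal cubes of side between $4$ and $8$, and let $n_Q$ be the number of points $\xi_i$ in the cube $Q$. Points within distance $4$ lie in equal or adjacent cubes. Hence
\[
2S\le c+\frac cN\sum_Qn_Q^2 .
\]
Multinomial counts are negatively associated \cite{JP}, so the expectation of a product of non-negative increasing functions of the individual counts is at most the product of their expectations. Since $n_Q\le N$, we have
\[
e^{cn_Q^2/N}\le1+\frac cN\,n_Q^2\,e^{cn_Q}.
\]
The variable $n_Q$ is binomial with bounded mean, so the right side has expectation at most $1+c/N$. Thus $\E e^{2S}\le c$. Together with $S\to0$ in probability, this gives $\E e^S\to1$ and proves \eqref{eq:second}. \qed

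\end{document}
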